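# Simple Lie algebras with toral Cartan subalgebras in characteristic 2

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over an algebraically closed field of characteristic 2, we classify the restricted simple Lie algebras of sufficiently large dimension that have a toral Cartan subalgebra. They form four series: special linear, orthogonal, general vectorial and divergence-free. For $p>7$, the corresponding classification is Wilson's theorem of 1983.

We deduce this from a theorem that does not require restrictedness. Suppose that the restricted closure of a simple Lie algebra contains a self-centralizing torus which meets the algebra in a subspace of large dimension. Then the algebra is special linear, orthogonal, or of Cartan type $W$ or $S$. No grading, filtration or Cartan matrix is assumed. We also describe the corresponding simple Lie superalgebras.

## 1. Introduction

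All algebras are finite-dimensional over an algebraically closed field $\mathbb K$ of characteristic $p$, and $p=2$ outside Subsection 1.1. The *restricted closure* $\overline{\mathfrak g}$ of a simple Lie algebra $\mathfrak g$ is the restricted subalgebra of $\mathfrak{der}\,\mathfrak g$ generated by $\mathfrak g$. A *toral Cartan subalgebra* of a restricted Lie algebra is a torus equal to its own centralizer.

### 1.1. On classification of simple Lie algebras

**For $p>7$**, Wilson [W2] proved that a restricted simple Lie algebra with a toral Cartan subalgebra is classical or a Jacobson–Witt algebra. This was a decisive step towards the classification of all restricted simple Lie algebras by Block and Wilson [BW].

**For $p>3$**, all simple Lie algebras are known, see the survey [PS].

**For $p=2$**, the problem is open, and examples keep accumulating [BGLLS, GGRZ, CSS]. The algebras with Cartan matrix were treated in [WK]. Without such an extra structure, the classification results known to us concern very small rank. Skryabin [Sk] excluded absolute toral rank 1. For rank 2, a partial result is proved in [GZ], and a classification has been announced by Grishkov and Premet. For restricted algebras of rank 3, necessary conditions are found in [BPQ], where the classification in ranks greater than 2 is posed as a problem.

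**1.1.1. On simple Lie superalgebras.** Bouarroudj, Lebedev, Leites and Shchepochkina [BLLS] showed that for $p=2$ two constructions, queerification and their "method 2", produce all simple Lie superalgebras from simple Lie algebras. Their theorem gives a list of superalgebras only where a list of Lie algebras is available. They also record Deligne's advice to begin with the restricted case. Below we obtain such a list for Wilson's class, in all large ranks.

### 1.2. The algebras that occur

We write $\mathfrak c$ for the center, which may be zero, and put $\mathfrak{psl}(n)=\mathfrak{sl}(n)/\mathfrak c$. As in [BLLS], $\mathfrak o_\Pi^{(2)}(2n)$ is the second derived algebra of the Lie algebra preserving a nondegenerate alternating form. Its quotient by the center is the simple algebra of type $D_n$.

Let $\mathcal O=\mathbb K[x_1,\dots,x_k]/(x_1^2,\dots,x_k^2)$. Let $\partial=(\partial_1,\dots,\partial_n)$ be commuting derivations of $\mathcal O$ which are linearly independent over $\mathcal O$ and preserve no nonzero proper ideal. For $\theta\in\mathbb K^n$, set
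$$
\mathfrak{vect}(\partial)=\bigoplus_i\mathcal O\partial_i,\qquad
\mathfrak{svect}(\partial,\theta)=\Big\{\sum f_i\partial_i\ \Big|\ \sum(\partial_i+\theta_i)f_i=0\Big\}.
$$
These are algebras of Cartan types $W$ and $S$, in the form given by Ree [R] and Jennings–Ree [JR]. For the identification of the former with the algebras $\mathfrak{vect}(n;\underline N)$, see [W1]. The partial derivatives, with $\theta=0$, give $\mathfrak{vect}(n;\underline 1)$ and $\mathfrak{svect}(n;\underline 1)$.

### 1.3. Summary of results

**Theorem A.** *There is an absolute constant $\ell_0$ with the following property. Let $\mathfrak g$ be a simple Lie algebra such that $\overline{\mathfrak g}$ has a toral Cartan subalgebra $\mathfrak t$, and let $\ell=\dim(\mathfrak g\cap\mathfrak t)$. If $\ell>\ell_0$, then $\mathfrak g$ is isomorphic to one of*
$$
\mathfrak{psl}(n),\qquad \mathfrak o_\Pi^{(2)}(2n)/\mathfrak c,\qquad \mathfrak{vect}(\partial),\qquad \mathfrak{svect}^{(1)}(\partial,\theta).
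$$
*In the last two cases, $\partial$ consists of $\ell$ and $\ell+1$ derivations, respectively.*

**Theorem B.** *There is an absolute constant $n_0$ with the following property. A restricted simple Lie algebra of dimension greater than $n_0$ has a toral Cartan subalgebra if and only if it is isomorphic to one of*
$$
\mathfrak{psl}(n),\qquad \mathfrak o_\Pi^{(2)}(2n)/\mathfrak c,\qquad \mathfrak{vect}(n;\underline 1),\qquad \mathfrak{svect}^{(1)}(n;\underline 1).
$$

Some bounds are necessary: $\mathfrak e(8)$ has $\ell=8$, and the Weisfeiler–Kac algebras $\mathfrak{wk}(4;a)$ have $\ell=4$. The bounds given by our proof are enormous, and we do not classify the algebras below them.

In §2, we pass to a generic torus and divide the problem into three cases. The Galois group used there is a version of the toral stabilizer of [BFS]. We produce its elements by the toral switching of Winter, Wilson and Premet, see [PS, §2.1].

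In §3, we treat the two cases that carry an invariant form. The coordinatization in 3.2 follows a standard pattern, cf. [AF]. The degeneration of modules in 3.4 is in the spirit of [PSk].

In §4, we treat the third case. We recover an algebra of functions from the root spaces and show that $\mathfrak g$ acts on it by vector fields.

In §5, we finish the proofs and pass to Lie superalgebras.

## 2. Generic tori

### 2.1. Notation

Let $\mathfrak g$ be simple, let $\mathfrak t$ be a toral Cartan subalgebra of $\overline{\mathfrak g}$, and let $r=\dim\mathfrak t$. We assume that $\ell>0$.

A *character* is an element $\gamma\in\mathfrak t^*$ with $\gamma(t^{[2]})=\gamma(t)^2$ for all $t$. The characters form an $\mathbb F_2$-structure $\Gamma$ on $\mathfrak t^*$. For characters, independence and the span $\langle\ \rangle$ are taken over $\mathbb F_2$. The roots span $\Gamma$, since $\mathfrak t$ acts faithfully on $\mathfrak g$.

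As $[\overline{\mathfrak g},\overline{\mathfrak g}]=\mathfrak g$, the root spaces $\mathfrak g_\alpha$ lie in $\mathfrak g$. The subalgebra they generate is an ideal, so it equals $\mathfrak g$. If $x\in\mathfrak g_\alpha$, then $x^{[2]}\in\ker\alpha\subset\mathfrak t$. We use the following notation:

- $b_\alpha\colon\mathfrak g_\alpha\times\mathfrak g_\alpha\to\mathfrak t$ is the bracket, and $N_\alpha$ is its radical;
- $P_\alpha=[\mathfrak g_\alpha,\mathfrak g_\alpha]$, and $P(\Lambda)=\sum_{0\ne\alpha\in\Lambda}P_\alpha$ for a subspace $\Lambda\subset\Gamma$;
- $\Gamma_\alpha$ is the space of characters that kill $x^{[2]}$ for all $x\in\mathfrak g_\alpha$.

Thus $\mathfrak g\cap\mathfrak t=P(\Gamma)$ and $r\ge2$. The number $\ell=r-\dim\overline{\mathfrak g}/\mathfrak g$ depends on $\mathfrak t$ only through $r$. Moreover,
$$
\bigcap_\alpha\Gamma_\alpha=0. \tag{1}
$$
Indeed, if $\gamma$ lies in this intersection, then $\ker\gamma\oplus\bigoplus\mathfrak g_\alpha$ is a restricted subalgebra containing $\mathfrak g$.

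### 2.2. The generic torus

Let $n=\dim\overline{\mathfrak g}$. Let $\Omega\subset\overline{\mathfrak g}$ consist of the elements $\xi$ such that the generalized kernel of $\operatorname{ad}\xi$ has dimension at most $r$, and $\xi^{[2]^n},\dots,\xi^{[2]^{n+r-1}}$ are linearly independent. This set is open and meets $\mathfrak t$.

For $\xi\in\Omega$, the generalized kernel contains the torus generated by the semisimple part of $\xi$, so the two coincide. Hence $\xi$ generates an $r$-dimensional toral Cartan subalgebra $\mathfrak t_\xi$. Write $\xi^{[2]^r}=\sum_{i<r}\psi_i(\xi)\xi^{[2]^i}$. Evaluation at $\xi$ identifies the characters of $\mathfrak t_\xi$ with the zeros of the separable polynomial $X^{2^r}+\sum\psi_i(\xi)X^{2^i}$. So the pairs formed by $\xi$ and a character of $\mathfrak t_\xi$ make up a finite étale cover $\widetilde\Omega\to\Omega$.

We now replace $\mathbb K$ by an algebraic closure of $\mathbb K(\Omega)$, and $\mathfrak t$ by $\mathfrak t_\xi$, where $\xi$ is the generic point. The conclusions of our theorems descend to the original field by the Nullstellensatz.

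The Galois group acts on $\overline{\mathfrak g}$ by semilinear automorphisms preserving $\mathfrak t$. Let $G\subset\mathrm{GL}(\Gamma)$ be its image. Since $\Omega$ is smooth, $G$ is the monodromy group of $\widetilde\Omega$.

**2.2.1. Lemma.** *Let $\alpha\neq\beta$ be roots and $y\in\mathfrak g_\beta$.*

1. *If $f\in\operatorname{Hom}(\Gamma,\mathbb F_2)$ vanishes on $\Gamma_\alpha$, then the map $\gamma\mapsto\gamma+f(\gamma)\alpha$ lies in $G$.*
2. *If $\gamma\in\Gamma_\alpha$ and $\gamma(y^{[2]})=0$, then $\gamma([y,x]^{[2]})=0$ for all $x\in\mathfrak g_\alpha$.*
3. *For $\kappa\in\mathbb K$, define $b^\kappa(x,x')=[x,x']+\kappa[[y,x],[y,x']]$ on $\mathfrak g_\alpha$. Suppose that $b_\alpha(H,J)=0$ for subspaces $H,J$. Then, for almost all $\kappa$, we have $b^\kappa(H^\kappa,J^\kappa)=0$ for some subspaces of the same dimensions. If $H=J$, we may take $H^\kappa=J^\kappa$.*

*Proof.* 1) Put $a=\alpha(\xi)$. Pull $\widetilde\Omega$ back along the map $x\mapsto\xi+x$, defined on a neighborhood of $0$ in $\mathfrak g_\alpha$. The monodromy group of the pullback at $0$ is contained in $G$. We have
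$$
(\xi+x)^{[2]}+a(\xi+x)=\xi^{[2]}+a\xi+x^{[2]}\in\mathfrak t .
$$
Therefore the values of the characters at $\xi+x$ are
$$
\gamma(\xi)+a\eta_\gamma,\qquad\text{where }\ \eta_\gamma^2+\eta_\gamma=\gamma(x^{[2]})/a^2\ \text{ and }\ \eta_\gamma(0)=0 .
$$
A nonzero quadratic form is not of the form $h^2+h$ with $h$ a rational function. By Artin–Schreier theory, the monodromy contains $\eta_\gamma\mapsto\eta_\gamma+f(\gamma)$ for every $f$ vanishing on $\Gamma_\alpha$. This is the required map.

2), 3) Set
$$
s=\frac{\lambda\beta(\xi)}{1+\lambda^2\alpha(y^{[2]})},\qquad \xi_\lambda=\xi+sy,\qquad x_\lambda=x+\lambda[y,x]\quad(x\in\mathfrak g_\alpha).
$$
Then $[\xi_\lambda,x_\lambda]=\big(\alpha(\xi)+\lambda s\,\alpha(y^{[2]})\big)x_\lambda$. For $\lambda$ in a neighborhood of $0$, the vectors $x_\lambda$ fill a root space of $\mathfrak t_{\xi_\lambda}$, say with root $\alpha_\lambda$.

The torus $\mathfrak t_{\xi_\lambda}$ lies in the restricted subalgebra $\mathfrak t\oplus\mathbb Ky$ and does not contain $y$. So projection along $y$ identifies it with $\mathfrak t$ as a vector space. This projection sends $x_\lambda^{[2]}$ to $x^{[2]}+\lambda^2[y,x]^{[2]}$, and it sends $b_{\alpha_\lambda}$ to $b^{\lambda^2}$.

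The curve $(\xi_\lambda,\alpha_\lambda)$ lies in one component of $\widetilde\Omega$, and $\lambda=0$ gives the generic point of that component. Hence every closed condition that is defined over the original field and holds at $\lambda=0$ holds along the curve. The conditions in 3) are closed, since Grassmannians are complete. This proves 3).

For 2), extend $\gamma$ to $\mathfrak t\oplus\mathbb Ky$ by $\gamma(y)=0$. The extension restricts to a character $\gamma_\lambda$ of $\mathfrak t_{\xi_\lambda}$. The same argument, applied to $\widetilde\Omega\times_\Omega\widetilde\Omega$, gives $0=\gamma_\lambda(x_\lambda^{[2]})=\lambda^2\gamma([y,x]^{[2]})$. ∎

### 2.3. Planes and composition algebras

A *plane* is a triple of roots with $\alpha_1+\alpha_2+\alpha_3=0$. When a plane is fixed, we put $A_i=\mathfrak g_{\alpha_i}$ and abbreviate the bracket of elements of different $A_i$ to $xy$. The Jacobi identity reads
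$$
[xy,z]=[x,yz]+[y,xz]\qquad(x\in A_1,\ y\in A_2,\ z\in A_3). \tag{2}
$$
For $x\in A_i$, put $q(x)=\alpha_j(x^{[2]})$; this is the same for both $j\ne i$. Let $q(\cdot,\cdot)$ be the polar form of $q$, let $R_i\subset A_i$ be its radical, and put $\bar A_i=A_i/R_i$.

**2.3.1. Lemma.** *Suppose that the three polar forms are nonzero. Then, for every ordering of the plane,*
$$
x(xy)=q(x)y,\qquad q(xy,z)=q(x,yz),\qquad q(xy)=q(x)q(y), \tag{3}
$$
*and $R_1A_2\subset R_3$, $q(R_1)=0$. The spaces $\bar A_i$ have a common dimension $\rho\in\{2,4,8\}$. If $\rho=8$, then all $R_i$ vanish.*

*Proof.* The first identity is clear. The second is obtained by applying $\alpha_2$ to (2). The third follows from
$$
q(xy)x=(xy)((xy)x)=q(x)(xy)y=q(x)q(y)x .
$$
The second identity gives $R_1A_2\subset R_3$. For $x\in R_1$ it follows that $q(x)A_2\subset R_2$, so $q(x)=0$.

Choose $u_1\in A_1$ and $u_2\in A_2$ with $q(u_1)=q(u_2)=1$, and put $u_3=u_1u_2$. Multiplication by $u_2$ and by $u_1$ identifies $A_1$ and $A_2$ isometrically with $A_3$. The bracket $A_1\times A_2\to A_3$ becomes the product $a\cdot b=(u_2a)(u_1b)$ on $A_3$, with unit $u_3$. Thus $\bar A_3$ is a composition algebra. By Hurwitz's theorem [SV, Ch. 1], it is $\mathbb K\times\mathbb K$, $\operatorname{Mat}(2)$ or the split octonions.

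Let $a\in A_i$, $w\in R_i$ and $b\in A_j$, where $j\ne i$. All three roots kill $[a,w]$, so $(ab)w=a(bw)$. Applying this rule four times, we get for $a,b\in A_3$ and $w\in R_1$
$$
(a\cdot b)w=(u_2a)\big(u_1(bw)\big)=a\big(u_2(u_1(bw))\big)=a\big(u_3(bw)\big).
$$
Hence the map sending $a$ to the operator $w\mapsto u_3(aw)$ is a homomorphism $(A_3,\cdot)\to\operatorname{End}R_1$. It kills associators, and it sends elements of nonzero norm to invertible operators.

The split octonions $\operatorname{Mat}(2)\oplus\operatorname{Mat}(2)v$ contain an associator of nonzero norm, namely $(ab)v-a(bv)=[a,b]v$ with $[a,b]=1$. So $R_1=0$ if $\rho=8$. ∎

Under the identifications in this proof, $u_1,u_2,u_3$ all become $1$. By (3), the bracket $\bar A_1\times\bar A_3\to\bar A_2$ becomes $(x,z)\mapsto x^*\cdot z$, where $*$ is the standard conjugation.

### 2.4. Three cases

We use McLaughlin's theorem [McL]. A proper irreducible subgroup of $\mathrm{GL}(r,\mathbb F_2)$ generated by transvections preserves a symplectic form $\omega$. It is the symplectic group, an orthogonal group, or one of the symmetric groups $S_{r+1}$, $S_{r+2}$ acting on the nontrivial composition factor of its permutation module.

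If $G=\mathrm{GL}(\Gamma)$, then any two independent tuples of characters of equal length are related by a semilinear automorphism of $\mathfrak g$. We call this *homogeneity*. It implies that every nonzero character is a root, and that
$$
\beta(P_\alpha)\neq0\quad\text{for all independent }\alpha,\beta. \tag{4}
$$
So Lemma 2.3.1 then applies to every plane, always with the same $\rho$.

**2.4.1. Proposition.** *One of the following holds.*

- **(I)** *The transvections of Lemma 2.2.1(1) generate one of McLaughlin's groups $G_0$, and $\mathfrak g=\overline{\mathfrak g}$. If $h_\alpha\in\mathfrak t$ is defined by $\gamma(h_\alpha)=\omega(\alpha,\gamma)$, then $x^{[2]}\in\mathbb Kh_\alpha$ for all $x\in\mathfrak g_\alpha$.*
- **(II)** *$G=\mathrm{GL}(\Gamma)$ and $\dim P_\alpha=1$. In this case $\dim P(\Lambda)=\min(\dim\Lambda,\ell)$ for all $\Lambda$.*
- **(III)** *$G=\mathrm{GL}(\Gamma)$, and $s=\dim P_\alpha$ satisfies $s(s+1)/2\ge\ell$.*

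*Proof.* We first show that the group $G_0$ generated by these transvections is irreducible. Let $\Delta\neq\Gamma$ be an invariant subspace and let $\gamma\in\Delta$. By Lemma 2.2.1(1), we have $\gamma\in\Gamma_\alpha$ for every root $\alpha\notin\Delta$.

Put $V=\sum_{\alpha\notin\Delta}\mathfrak g_\alpha$. Then $V+[V,V]$ is a nonzero ideal, so it equals $\mathfrak g$. Hence $\gamma$ kills $P(\Gamma)$, and $x\mapsto\gamma(x^{[2]})$ is additive on every root space. The root spaces with weight in $\Delta$ are spanned by brackets of root vectors of $V$. By Lemma 2.2.1(2), the character $\gamma$ kills their squares too. So $\gamma=0$ by (1).

Suppose that $G_0\neq\mathrm{GL}(\Gamma)$. A symplectic transvection with center $\alpha$ has axis $\alpha^\perp$. Thus $\Gamma_\alpha\supset\alpha^\perp$, that is, $x^{[2]}\in\mathbb Kh_\alpha$ for $x\in\mathfrak g_\alpha$. The roots with $P_\alpha\ne0$ form a nonempty $G_0$-stable set, so they span $\Gamma$. Hence $P(\Gamma)=\mathfrak t$, and we are in case (I).

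Now let $G=\mathrm{GL}(\Gamma)$. By (2) and (3), we have $P_{\alpha+\beta}\subset P_\alpha+P_\beta$. By homogeneity, $\dim P(\Lambda)=s_1+\dots+s_k$ for $\dim\Lambda=k$, where $s=s_1\ge s_2\ge\cdots$ and $\sum s_i=\ell$. If the nonzero $s_i$ decrease strictly, we are in case (III).

Suppose instead that $s_k=s_{k+1}>0$. Fix $\Lambda$ of dimension $k-1$, and denote images in $\mathfrak t/P(\Lambda)$ by bars. Fix $\alpha\notin\Lambda$ and a nonzero linear form $\lambda$ on $\bar P_\alpha$. Let $\beta\notin\Lambda+\langle\alpha\rangle$.

The spaces $\bar P_\alpha$, $\bar P_\beta$, $\bar P_{\alpha+\beta}$ are pairwise complementary in their sum. Extend $\lambda$ by zero on $\bar P_\beta$. Let $\lambda'$ vanish on $\bar P_\alpha$ and agree with $\lambda$ on $\bar P_{\alpha+\beta}$. In the plane $(\alpha,\beta,\alpha+\beta)$, consider the nonzero forms
$$
\phi_1=\lambda b_\alpha,\qquad\phi_2=\lambda'b_\beta,\qquad\phi_3=\lambda b_{\alpha+\beta}.
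$$
By (2), we have $\phi_3(xy,z)=\phi_1(x,yz)=\phi_2(y,xz)$. Evaluate $\phi_3(xy,x'y')+\phi_3(x'y,xy')$ by each of these two rules, using (3). This gives
$$
q(y,y')\,\phi_1(x,x')=q(x,x')\,\phi_2(y,y').
$$
So $\beta b_\alpha\in\mathbb K\phi_1$. The form $\phi_1$ does not depend on $\beta$, and the allowed $\beta$ span $\mathfrak t^*$. Thus $s=1$, and we are in case (II). ∎

## 3. Algebras with an invariant form: cases (I) and (II)

### 3.1. The form

For a subspace $\Lambda\subset\Gamma$, put $\mathfrak g(\Lambda)=P(\Lambda)\oplus\bigoplus_{0\ne\alpha\in\Lambda}\mathfrak g_\alpha$. In case (I), take $\Lambda=\Gamma$. In case (II), take any $\Lambda$ of dimension at most $\ell$; note that $\ell\ge2$ by (4).

In case (II) there is also an additive map $\alpha\mapsto h_\alpha$ on $\Lambda$ with $P_\alpha=\mathbb Kh_\alpha$. To see this, choose a basis $\gamma_i$ of $\Lambda$. Choose nonzero $h_i\in P_{\gamma_i}$ whose sum spans $P_{\sum\gamma_i}$. Let $I$ be a nonempty set of indices and $\alpha=\sum_{i\in I}\gamma_i$. The line $P_\alpha$ lies in the span of the $h_i$ with $i\in I$. It also lies in the span of $\sum h_i$ and the $h_j$ with $j\notin I$. So it is spanned by $\sum_{i\in I}h_i$.

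In both cases, $\omega(\alpha,\beta)=\beta(h_\alpha)$ is biadditive and alternating. Define a symmetric form on $\mathfrak g(\Lambda)$ by making distinct weight spaces orthogonal and setting
$$
[x,x']=(x,x')h_\alpha\quad(x,x'\in\mathfrak g_\alpha),\qquad (h_\alpha,h_\beta)=\omega(\alpha,\beta).
$$
For independent $\alpha,\beta$, the vectors $h_\alpha,h_\beta$ are linearly independent. So (2) shows that the form is invariant.

Any two roots lie in such a $\Lambda$. Hence $\bigoplus N_\alpha$ is a proper ideal of $\mathfrak g$, and so it vanishes. Thus the form is nondegenerate on every root space. Each root $\alpha$ lies in a plane $(\alpha,\beta,\alpha+\beta)$ with $\omega(\alpha,\beta)\ne0$. Lemma 2.3.1 now gives
$$
\dim\mathfrak g_\alpha\in\{2,4,8\}. \tag{5}
$$

In case (I), every root is the center of a transvection of $G_0$. For $r>8$, these centers form a single orbit. It consists of all nonzero vectors for the symplectic group, of the nonsingular vectors for an orthogonal group, and of the vectors $\varepsilon_i+\varepsilon_j$ for $S_n$. So this orbit is the set of roots. In this situation, and in case (II), we write $d$ for the common dimension of the root spaces.

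### 3.2. Symmetric groups

**3.2.1. Proposition.** *In case (I), let $r>8$ and $G_0=S_n$. Then $\mathfrak g\simeq\mathfrak{psl}(n)$ or $\mathfrak g\simeq\mathfrak o_\Pi^{(2)}(2n)/\mathfrak c$.*

*Proof.* Write $\mathfrak g_{ij}=\mathfrak g_{ji}$ for the root spaces. Different letters will denote different indices. We have $[\mathfrak g_{ij},\mathfrak g_{kl}]=0$, and $x^{[2]}=q(x)h_{ij}$ for $x\in\mathfrak g_{ij}$.

Choose $u_{1i}=u_{i1}\in\mathfrak g_{1i}$ of norm $1$, and put $u_{ij}=[u_{1i},u_{1j}]$. By (3) and the Jacobi identity, $q(u_{ij})=1$ and $[u_{ij},u_{jk}]=u_{ik}$.

Attach the space $\mathfrak g_{ij}$ to the *ordered* pair $(i,j)$. Attach the isometry $\operatorname{ad}u_{ik}$ to the edge $(i,j)\to(k,j)$, and $\operatorname{ad}u_{jl}$ to the edge $(i,j)\to(i,l)$. Opposite edges carry inverse maps. By the Jacobi identity, the composite is the identity around each triangle in which one index varies, and around each square $(i,j),(k,j),(k,l),(i,l)$.

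These triangles and squares form the 2-skeleton of the convex hull of the roots of type $A_{n-1}$, which is simply connected. So we obtain a quadratic space $A$ and compatible isometries $A\to\mathfrak g_{ij}$, written $a\mapsto a_{ij}$. There is an element $1\in A$ with $1_{ij}=u_{ij}$. There is also a linear map $*$, independent of $i$ and $j$, with $a_{ij}=(a^*)_{ji}$.

Define a product on $A$ by $[a_{ij},b_{jk}]=(ab)_{ik}$. Applying $\operatorname{ad}u_{il}$ or $\operatorname{ad}u_{kl}$ shows that it does not depend on $i$ or $k$. Applying $\operatorname{ad}u_{jl}$ to $[a_{il},b_{jk}]=0$ shows that it does not depend on $j$. The Jacobi identity for $a_{ij},b_{jk},c_{kl}$ says that the product is associative.

By (3), $A$ is a composition algebra with unit $1$ and conjugation $*$. So $A=\mathbb K\times\mathbb K$ or $A=\operatorname{Mat}(2)$. All brackets in $\mathfrak g$ now agree with those of the matrices $aE_{ij}+a^*E_{ji}$ and $E_{ii}+E_{jj}$ over $A$, taken modulo the center. These matrices span $\mathfrak{sl}(n)$ and $\mathfrak o_\Pi^{(2)}(2n)$, respectively. ∎

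### 3.3. Symplectic and orthogonal groups

We need the following classical fact.

**3.3.1. Lemma.** *Let $M\ne0$ be a module over a nilpotent Lie algebra $\mathfrak n$. Then the stabilizer in $\mathfrak n$ of some line in $M$ has codimension at most $\log_2\dim M$.*

*Proof.* We may assume that $M$ is simple and faithful, and that $\mathfrak n$ is not commutative. Take a noncentral element $x$ of the second center. Its centralizer has codimension $1$, and $[x,y]$ acts as $1$ for some $y$. An eigenspace $M'$ of $x$ is stable under this centralizer. The operator $y$ is injective on $M'$, and $M'\cap yM'=0$. So $\dim M'\le\frac12\dim M$, and induction applies. ∎

**3.3.2. Proposition.** *In case (I), if $G_0$ is symplectic or orthogonal, then $r\le8$.*

*Proof.* Suppose that $r=2k>8$. Take roots $\alpha,\gamma$ with $\omega(\alpha,\gamma)=1$, and a Lagrangian subspace $\Lambda\ni\alpha$. In the orthogonal case, the quadratic form is linear and nonzero on $\Lambda$. So in both cases at least $2^{k-2}$ roots $\beta\in\Lambda$ satisfy $\omega(\beta,\gamma)=1$.

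In $\mathfrak n=\mathfrak g(\Lambda)$, the subspace $P(\Lambda)$ is central, and every root vector satisfies $(\operatorname{ad}x)^2=0$. By the Engel–Jacobson theorem, $\mathfrak n$ is nilpotent. Apply Lemma 3.3.1 to $M=\bigoplus_{\beta\in\Lambda}\mathfrak g_{\gamma+\beta}$, and extend the eigenvalue of the stabilizer to a linear form $\lambda$ on $\mathfrak n$. The stabilizer is isotropic for the form $\lambda([\cdot,\cdot])$. So this form has rank at most $2(k+\log_2d)$.

On $P(\Lambda)$ we have $\lambda=\gamma$. Hence $\lambda=(h_\gamma+y,\cdot)$ for some $y\in\mathfrak n$. The invariant form is nondegenerate on $\mathfrak n/P(\Lambda)$, so the rank of $\lambda([\cdot,\cdot])$ equals the rank of $\operatorname{ad}(h_\gamma+y)$ on this quotient. On the factors of the lower central series, this operator acts as $\operatorname{ad}h_\gamma$. Its rank is therefore at least $2^{k-2}d$.

Thus $2^{k-2}d\le2(k+\log_2d)$, which is false for $k\ge5$ and $d\ge2$. ∎

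### 3.4. The full linear group

Suppose that we are in case (II) and $\ell\ge200$. Put $k=100$.

We claim that on every $k$-dimensional $\Lambda$ the Gram matrix of $\omega$ is invertible. Start with one such $\Lambda$, and choose $k$ characters that are linearly independent on $P(\Lambda)$. On the space they span together with $\Lambda$, the form $\omega$ has rank at least $k$. So its Gram matrix has an invertible principal $k\times k$ submatrix. Homogeneity gives the claim.

Fix a $k$-dimensional $\Lambda$ and put $L=\mathfrak g(\Lambda)$. The invariant form on $L$ is nondegenerate.

**3.4.1. Lemma.** *If $0\ne y\in L$, then $\operatorname{ad}_Ly$ has rank greater than $206$.*

*Proof.* Suppose that the rank is at most $206$. Let $\Lambda'$ be the span of the roots $\alpha$ for which the component $y_\alpha$ is nonzero. If $\Lambda'=0$, then $y\in P(\Lambda)$ is nonzero on at least $2^{k-1}$ roots in $\Lambda$, a contradiction. So $\Lambda'\neq0$. By (3) and (4), $\operatorname{ad}y$ is nonzero on the sum of the root spaces in each nontrivial coset of $\Lambda'$. Each of these sums is stable under $\operatorname{ad}y$, so there are at most $206$ such cosets. In particular, $\dim\Lambda'>d$.

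Take independent $\alpha_0,\dots,\alpha_d$ with $y_{\alpha_i}\ne0$. Choose $x_i\in\mathfrak g_{\alpha_i}$ so that $y_i=[x_i,y]$ has weight zero component $h_{\alpha_i}$. Each $\operatorname{ad}_Ly_i$ has rank at most $412$. Choose $\beta_0,\dots,\beta_d\in\Lambda$ with $\det\big(\omega(\alpha_i,\beta_j)\big)\ne0$.

For $0\ne\gamma\in\Lambda$, choose $a_\gamma,a'_\gamma\in\mathfrak g_\gamma$ with $[a_\gamma,a'_\gamma]=h_\gamma$. Put $a_0=a'_0=0$. Define a matrix $F$, with rows and columns indexed by $\Lambda$, by
$$
F(\gamma,\gamma')=\det\Big(\big(y_i,\ [a_{\gamma+\beta_j},a'_{\gamma'+\beta_j}]\big)\Big)_{0\le i,j\le d}.
$$

If $\gamma\ne\gamma'$, the $d+1$ brackets lie in the $d$-dimensional space $\mathfrak g_{\gamma+\gamma'}$, so $F(\gamma,\gamma')=0$. On the diagonal,
$$
F(\gamma,\gamma)=\det\big(\omega(\alpha_i,\beta_j)+\omega(\alpha_i,\gamma)\big).
$$
This is a nonzero constant plus an additive function of $\gamma$, so it is nonzero for at least half of all $\gamma$. Hence $\operatorname{rank}F\ge2^{99}$.

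On the other hand, fix $i$ and $j$. The $(i,j)$ entry, viewed as a matrix in $(\gamma,\gamma')$, has rank at most $412$, by invariance of the form. Rank is submultiplicative under entrywise products. Expanding the determinant and using $d\le8$, we get $\operatorname{rank}F\le9!\cdot412^9<2^{97}$. This is a contradiction. ∎

**3.4.2. Proposition.** *In case (II), $\ell$ is bounded by an absolute constant.*

*Proof.* We may assume that $\ell\ge200$ and keep the notation above. Let $Z\subset\mathfrak t$ be the common kernel of $\Lambda$. Then $\mathfrak t=P(\Lambda)\oplus Z$, and $L\oplus Z$ is a restricted subalgebra in which $Z$ is central. For $x\in L$, write
$$
x^{[2]}=x^{\{2\}}+\sigma(x),\qquad x^{\{2\}}\in L,\quad \sigma(x)\in Z .
$$
The map $\sigma$ is additive. So each $\mu\in\Gamma$ defines $\chi_\mu\in L^*$ by $\chi_\mu(x)^2=\mu(\sigma(x))$.

By homogeneity, the kernel of the additive map $\mu\mapsto\chi_\mu$ is $\Lambda$ or $\Gamma$. Suppose that it is $\Gamma$. Then $\sigma=0$, so $P(\Lambda)$ is a subtorus for every $k$-dimensional $\Lambda$. Take two such spaces meeting in $\langle\alpha\rangle$. The intersection of the two subtori is $P_\alpha$, because $\ell\ge2k$. So $P_\alpha$ is a one-dimensional torus, and it is killed by a hyperplane of $\Gamma$. This contradicts (4). Hence the kernel is $\Lambda$.

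Consider the variety of pairs $(T,\chi)$, where $T$ is a representation of $L$ by matrices of size $2^kd$, $\chi\in L^*$, and
$$
T(x)^2+T(x^{\{2\}})=\chi(x)^2\qquad(x\in L).
$$
It is defined by equations of degree at most $2$ in a bounded number of variables. By Bézout's theorem, it has a bounded number of irreducible components.

For $\mu\notin\Lambda$, the module $\bigoplus_{\alpha\in\Lambda}\mathfrak g_{\mu+\alpha}$ gives a point with $\chi=\chi_\mu$. So $\chi$ takes at least $2^{r-k}-1$ values. If $\ell$, and hence $r$, is large enough, then $\chi$ is nonconstant on some irreducible curve in the variety.

Expanding at a pole of $\chi$ on this curve, we get a point $(T,\chi)$ over $\mathbb K((s))$. After adjoining $\sqrt s$ and renaming it $s$, we may write $\chi=\epsilon^{-2}\lambda_s$. Here $\epsilon$ is a positive power of $s$, and $\lambda_s\in L^*[[s]]$ has constant term $\lambda\ne0$. The operators $Y_x=\epsilon(T(x)+\chi(x))$ depend linearly on $x$ and satisfy
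$$
Y_x^2=\epsilon Y_{x^{\{2\}}}+\lambda_s(x^{\{2\}}).
$$
By this relation and its polarization, the $\mathbb K[[s]]$-algebra they generate is spanned by the ordered square-free monomials in the operators attached to a basis of $L$. It therefore preserves a lattice.

Reducing this lattice modulo $s$, we get a module of dimension $2^kd\le2^{103}$ over the Clifford algebra of the quadratic form $\lambda(x^{\{2\}})$. If the polar form $\lambda([\cdot,\cdot])$ has rank $c$, this Clifford algebra contains $\operatorname{Mat}(2^{c/2})$ as a unital subalgebra. Hence $c\le206$. Writing $\lambda=(y,\cdot)$, we get $\operatorname{rank}\operatorname{ad}_Ly=c$, contrary to Lemma 3.4.1. ∎

## 4. Vectorial algebras: case (III)

In this section we are in case (III), and $\ell$ is sufficiently large. A number is *bounded* if it does not exceed an absolute constant. Since $\dim P_\alpha$ tends to infinity with $\ell$, so does the codimension of $N_\alpha$. We may therefore use the following statement for each of the finitely many bounds that arise below:
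$$
N_\alpha\ \text{ contains no subspace of bounded codimension in }\mathfrak g_\alpha. \tag{6}
$$
In particular, Lemma 2.3.1 gives $\rho=2m$ with $m\in\{1,2\}$.

For independent $\alpha,\beta$, let $R_{\alpha\beta}\subset\mathfrak g_\alpha$ be the radical of $\beta b_\alpha$. It has codimension $\rho$. In a plane, for $y\in A_2$, we write $Y$ for $\operatorname{ad}y$ acting between $A_1$ and $A_3$.

### 4.1. A large commutative subspace of a root space

**4.1.1. Lemma.** $[R_{\alpha\beta},R_{\alpha\beta}]=0$.

*Proof.* The forms $\gamma b_\alpha$, for $\gamma\in\Gamma$, make up an additive subgroup of $\Lambda^2\mathfrak g_\alpha^*$ whose nonzero members have rank $\rho$. Let $f,g,h$ be members, with $f\ne0$. In terms of divided powers in the exterior algebra, $g$ vanishes on the radical of $f$ if and only if $f^{(m)}g=0$. For $m=1$, this follows from $(f+g)^{(2)}=0$.

Let $m=2$. From $(f+g)^{(3)}=0$ and $(f+g+h)^{(3)}=0$ we get
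$$
f^{(2)}g=fg^{(2)},\qquad fgh=0 .
$$
Suppose that $f^{(2)}g\neq0$. Let $S\subset\mathfrak g_\alpha^*$ be the sum of the supports of $f$ and $g$. The nonzero element $f^{(2)}g=fg^{(2)}$ of $\Lambda^6S$ is annihilated by all of $S$, so $\dim S=6$.

In $\mathfrak g_\alpha/S^\perp$, the radicals of $f$, $g$ and $f+g$ are two-dimensional and mutually orthogonal for all three forms. On each radical, the other two forms are nondegenerate. So the three radicals form a direct sum, and
$$
f=\omega_1+\omega_2,\qquad g=\omega_2+\omega_3,
$$
where the $\omega_i$ have rank $2$ and independent supports.

The element $fg=\omega_1\omega_2+\omega_1\omega_3+\omega_2\omega_3$ is annihilated by no nonzero linear form. Contracting $fgh=0$ with $v\in S^\perp$ therefore gives $h(v,\cdot)=0$ for all $h$. Thus $S^\perp\subset N_\alpha$, contrary to (6). ∎

**4.1.2. Lemma.** *Let $m=2$. If $H\subset\mathfrak g_\alpha$ is a hyperplane and $J\subset\mathfrak g_\alpha$ has codimension at most $20$, then $[H,J]\ne0$.*

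*Proof.* Suppose the contrary. By homogeneity, such subspaces $H_i,J_i$ exist in every $A_i$ of a plane. Thus
$$
[x,w]=l_i(x)\pi_i(w)\qquad(x\in A_i,\ w\in J_i),
$$
where $0\ne l_i\in A_i^*$ and $\pi_i\colon A_i\to\mathfrak t$ is linear.

Write $\equiv$ for equality of linear maps on a subspace of bounded codimension. By (6), $\pi_i\not\equiv0$. Lemma 4.1.1 then gives $l_i(R_i)=0$.

Identify all $\bar A_i$ with $\operatorname{Mat}(2)$. Then $l_3(xy)=\operatorname{tr}(cxy)$ for some matrix $c\ne0$, and the map $y\mapsto yc$ has rank at least $2$. So for generic $y\in A_2$, the forms $l_1$ and $l_3Y$ are linearly independent and $q(y)\ne0$.

For such $y$, apply Lemma 2.2.1(3) with some $\kappa\ne0$. It shows that
$$
l_1(x)\pi_1+\kappa\,l_3(yx)\,\pi_3Y\equiv0
$$
for all $x$ in a hyperplane. The two coefficients do not both vanish on this hyperplane. Hence $\pi_3Y\equiv a\pi_1$ for some $a\ne0$. Since $Y^2=q(y)$, we also get $\pi_1Y\equiv a'\pi_3$ for some $a'$.

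Choose generic $y_1,\dots,y_4$ that form a basis modulo $R_2$, with corresponding constants $a_i,a_i'$. Then
$$
q(y_i,y_j)\pi_1=\pi_1(Y_iY_j+Y_jY_i)\equiv(a_i'a_j+a_j'a_i)\pi_1 .
$$
So the matrix $\big(q(y_i,y_j)\big)$ has rank at most $2$. But its rank is $4$. ∎

**4.1.3. Proposition.** *The subspace $B_\alpha=\sum_\beta R_{\alpha\beta}$ is commutative and has codimension $m$ in $\mathfrak g_\alpha$.*

*Proof.* The space $B_\alpha$ is the sum of at most five of the $R_{\alpha\beta}$. By Lemma 4.1.1, their intersection lies in
$$
B'=\{w\in B_\alpha\mid[w,B_\alpha]=0\}.
$$
So $B'$ has codimension at most $20$ in $\mathfrak g_\alpha$.

For $\gamma\notin\langle\alpha\rangle$, let $e$ be the rank of $\gamma b_\alpha$ on $\mathfrak g_\alpha\times B'$. By homogeneity, $e$ does not depend on $\gamma$, and by (6) it is positive. Since $B'$ is orthogonal to $B_\alpha$, the block triangular shape of the Gram matrix gives
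$$
2e+\operatorname{rank}\big(\gamma b_\alpha|_{B_\alpha}\big)\le2m .
$$
If $e=m$, then $B_\alpha$ is commutative, so $B'=B_\alpha$ and $\dim B_\alpha/R_{\alpha\gamma}=m$. This is the assertion.

It remains to exclude $m=2$, $e=1$. In that case the pairings on $\mathfrak g_\alpha\times B'$ form an additive group of tensors of rank at most $1$. So they have a common left factor or a common right factor. The former contradicts Lemma 4.1.2, and the latter contradicts (6). ∎

### 4.2. A tensor decomposition

In a plane, put $B_i=B_{\alpha_i}$ and $\bar B_i=B_i/R_i$. For $a\in A_i$, let $\tau(a)\colon R_i\to\mathfrak t$ be the map $w\mapsto[a,w]$.

**4.2.1. Lemma.**

1. *The kernel of $\tau$ on $A_i$ is $B_i$.*
2. *$B_1B_2\subset B_3$ and $R_1R_2\subset N_{\alpha_3}$.*
3. *$q(B_i)\ne0$, and $yB_1+B_3=A_3$ for generic $y\in A_2$.*
4. *$\tau(A_3)Y\subset\tau(A_1)$ for all $y\in A_2$.*

*Proof.* 1) The kernel contains $B_i$. A larger kernel would contradict (6) if $m=1$, and Lemma 4.1.2 if $m=2$.

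2) Use (2). If $x\in B_1$, $y\in B_2$ and $z\in R_3$, its right side vanishes, so $\tau(xy)=0$. If $x\in R_1$ and $y\in R_2$, its right side vanishes for all $z\in A_3$.

3) Suppose that $q(B_i)=0$ for one $i$, and hence for all $i$.

Let $m=1$. In suitable coordinates, the trilinear form $q(xy,z)$ on $\bar A_1\times\bar A_2\times\bar A_3$ is $x_1y_1z_1+x_2y_2z_2$, and each $\bar B_i$ is a coordinate axis. The product $\bar B_i\bar B_j$ is nonzero exactly when the two axes have the same number. Two of the three numbers agree, so by homogeneity all three agree. Then $q(B_1B_2,B_3)\neq0$, contrary to 2) and the commutativity of $B_3$.

Let $m=2$. The totally singular subspace $\bar B_1\subset\operatorname{Mat}(2)$ is a minimal left or right ideal. Conjugation interchanges these two kinds of ideals. So one of $\bar B_1\bar A_2$ and $\bar B_1\bar A_3$ has dimension $2$, and the other has dimension $4$. This contradicts homogeneity.

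Hence $q(B_i)\neq 0$, and in Lemma 2.3.1 we may choose $u_1\in B_1$ and $u_2\in B_2$. By 2), all $\bar B_i$ are then identified with one subspace $\bar B$, which contains $1$ and is orthogonal to $1$. For $m=1$, this gives $\bar B=\mathbb K1$. For $m=2$, it gives $\bar B=\mathbb K1+\mathbb KE_{12}$ in a suitable basis. The space $\bar B\cdot y$ is complementary to $\bar B$ for any nonscalar $y$ in the first case, and for $y=E_{21}$ in the second. So it is complementary for generic $y$.

4) By linearity, we may take $y$ generic. By Lemma 2.2.1(3), for generic $\kappa$ the map $b^\kappa$ on $A_1$ has an isotropic subspace $H$ of codimension $m$. The form
$$
\alpha_2b^\kappa=(1+\kappa q(y))\,q(\cdot,\cdot)
$$
has rank $2m$, so $H$ contains its radical $R_1$. Therefore the linear map
$$
a\longmapsto b^\kappa(a,\cdot)|_{R_1}=\tau(a)+\kappa\,\tau(ya)Y
$$
kills $H$ and has rank at most $m$. By 1) and 3), it maps $Y^{-1}B_3$ onto the $m$-dimensional space $\tau(A_1)$, and it maps $B_1$ onto $\tau(A_3)Y$. The inclusion follows. ∎

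Put $U_\alpha=(\mathfrak g_\alpha/B_\alpha)^*$. The bracket defines a map $\pi\colon B_\alpha\to U_\alpha\otimes\mathfrak t$ with kernel $N_\alpha$.

By parts 1) and 4) of the lemma, each $y\in A_2$ defines a map $A_3/B_3\to A_1/B_1$, $c\mapsto c'$, through $\tau(c)Y=\tau(c')$. Denote its transpose by $y\colon U_{\alpha_1}\to U_{\alpha_3}$, and define $y\colon U_{\alpha_3}\to U_{\alpha_1}$ in the same way. These maps depend linearly on $y$, and
$$
y^2=q(y),\qquad \pi(yw)=(y\otimes1)\pi(w)\quad(w\in R_1\oplus R_3). \tag{7}
$$

**4.2.2. Proposition.** *We have $N_\alpha=0$. There is a subspace $D\subset\mathfrak t$ such that $\pi$ identifies $B_\alpha$ with $U_\alpha\otimes(D\cap\ker\alpha)$ for every $\alpha\ne0$. Any four independent characters are linearly independent on $D$.*

*Proof.* By (7), $\bigoplus N_\alpha$ is a proper ideal, so it vanishes. We identify $B_\alpha$ with its image under $\pi$.

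The Clifford algebra of a nondegenerate $2m$-dimensional subspace of $A_2$ is $\operatorname{Mat}(2^m)$. By (7), it acts on $U_{\alpha_1}\oplus U_{\alpha_3}$, which has dimension $2m=2^m$. So it acts as the full endomorphism algebra. The submodule $R_1\oplus R_3$ of $(U_{\alpha_1}\oplus U_{\alpha_3})\otimes\mathfrak t$ therefore equals $(U_{\alpha_1}\oplus U_{\alpha_3})\otimes Z$ for some $Z\subset\mathfrak t$.

Summing over planes gives $B_\alpha=U_\alpha\otimes D_\alpha$ with $D_\alpha\subset\ker\alpha$. Also $R_{\alpha\beta}=U_\alpha\otimes(D_\alpha\cap\ker\beta)$. It follows that
$$
D_\alpha\cap\ker\beta=D_\beta\cap\ker\alpha=D_\alpha\cap D_\beta
$$
is a hyperplane in both $D_\alpha$ and $D_\beta$.

Subspaces that meet pairwise in hyperplanes either share a hyperplane, or all lie in a space of dimension one greater. A common hyperplane of the $D_\alpha$ would be killed by all characters, so it would be zero. This is impossible, since $\dim\mathfrak g_\alpha=m(\dim D_\alpha+1)$ is large. So every $D_\alpha$ is a hyperplane in $D=\sum D_\alpha$. As $\alpha(D_\beta)\ne0$, we get $D_\alpha=D\cap\ker\alpha$.

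Finally, $\dim D\ge4$, so some four characters are linearly independent on $D$. Homogeneity completes the proof. ∎

### 4.3. The algebra of functions

Put $U_0=\mathbb K$ and $U=\bigoplus_{\alpha\in\Gamma}U_\alpha$. For $f\in U_\alpha$ and $z\in D\cap\ker\alpha$, write $fz$ for the element $f\otimes z$ of $B_\alpha$. For $\alpha=0$, this means a scalar multiple of $z$.

Let $\mathfrak t$ act on $U_\alpha$ by $\alpha$. A root vector $y\in\mathfrak g_\delta$ already acts on $U_\alpha$ for $\alpha\notin\langle\delta\rangle$. Let it act on $U_\delta$ by the natural pairing with values in $U_0$, and on $U_0$ by zero. For every weight vector $y\in\overline{\mathfrak g}$ of weight $\delta$, we then have
$$
[y,fz]=y(f)z\qquad\text{if }f\in U_\alpha,\ z\in D,\ \alpha(z)=\delta(z)=0. \tag{8}
$$
Any three weights kill some nonzero $z\in D$. So (8) and the Jacobi identity show that $U$ is a $\overline{\mathfrak g}$-module.

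By Lemma 4.2.1(2), we now have $R_1R_2=0$ in every plane. Together with the commutativity of $B_\alpha$, this gives
$$
[fz,gz']=0\qquad\text{if the weights of $f$ and $g$ kill both $z$ and $z'$.} \tag{9}
$$
Let $f\in U_\alpha$ and $\gamma\notin\langle\alpha\rangle$. By (8) and (9), the element $fz$ kills $U_\gamma$ whenever $\gamma(z)=0$. Hence there is a map $M_f\colon U_\gamma\to U_{\alpha+\gamma}$, linear in $f$, such that
$$
fz\ \text{ acts on $U_\gamma$ as }\ \gamma(z)M_f\qquad(z\in D\cap\ker\alpha). \tag{10}
$$
We write $fg=M_fg$ for $g\in U_\gamma$.

**4.3.1. Lemma.** *Let $\Lambda\subset\Gamma$ have dimension at most $3$. Let $f\in U_\alpha$, $g\in U_\beta$ and $y\in\mathfrak g_\delta$, where $\alpha,\beta,\delta\in\Lambda$. The following hold on $U^\Lambda=\bigoplus_{\gamma\notin\Lambda}U_\gamma$.*

1. *$[M_f,M_g]=0$ and $[y,M_f]=M_{y(f)}$. Moreover, $M_f\ne0$ if $f\ne0$.*
2. *$M_fM_g=M_{fg}$ if $\alpha$ and $\beta$ are independent.*
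3. *$M_f^2=\nu(f)^2$, where $\nu$ is a nonzero linear form on $U_\alpha$ that does not depend on $\Lambda$.*

*Proof.* 1) For a coset $\gamma+\Lambda\ne\Lambda$, choose $z\in D$ killed by $\Lambda$ with $\gamma(z)=1$. On this coset, $M_f$ is the action of $fz$. So the two identities are (9) and (8). If $f\ne0$ and $\alpha\ne0$, then some $y\in\mathfrak g_\alpha$ has $y(f)=1$. Thus $[y,M_f]=1$, and $M_f\neq0$.

2) Choose $z\in D$ with $\alpha(z)=0$ and $\beta(z)=1$, and put $y=fz$. Then $y(g)=fg$. By (10) and 1), we have $[y,M_g]=M_fM_g$. Now apply the second identity of 1).

3) We may assume that $\alpha\ne0$. By (7) and (10),
$$
\gamma(z)^2M_f^2=\gamma\big((fz)^{[2]}\big)\quad\text{on }U_\gamma .
$$
So $M_f^2$ is a scalar $\nu_\gamma$ on $U_\gamma$. Let $\gamma,\gamma'$ be independent modulo $\alpha$. Choose $z\in D\cap\ker\alpha$ with $\gamma(z)=1$ and $\gamma'(z)=0$. The right side above is additive in $\gamma$, so $\nu_{\gamma+\gamma'}=\nu_\gamma$. Thus the scalar does not depend on $\gamma$.

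Its square root is linear in $f$, by 1). If it vanished identically, then $q$ would vanish on $B_\alpha$, contrary to Lemma 4.2.1(3). ∎

Choose a basis $\gamma_1,\dots,\gamma_r$ of $\Gamma$ and elements $u_{\gamma_i}\in U_{\gamma_i}$ with $\nu(u_{\gamma_i})=1$. Put $u_0=1$, and define recursively
$$
u_{\alpha+\gamma_i}=u_\alpha u_{\gamma_i}\qquad(\alpha\in\langle\gamma_1,\dots,\gamma_{i-1}\rangle).
$$
Apply the lemma with $\Lambda=\langle\alpha,\beta,\gamma_i\rangle$. Induction on $i$ gives $\nu(u_\alpha)=1$ for all $\alpha$, and $u_\alpha u_\beta=u_{\alpha+\beta}$ for all independent $\alpha,\beta$.

If $m=2$, also choose $0\ne v\in U_{\gamma_1}$ with $\nu(v)=0$, and put $v_\alpha=u_{\alpha+\gamma_1}v$ for $\alpha\ne0$. Then $u_\alpha,v_\alpha$ is a basis of $U_\alpha$. For independent $\alpha,\beta$, the lemma with $\Lambda=\langle\alpha,\beta,\gamma_1\rangle$ gives
$$
u_\alpha v_\beta=v_\beta u_\alpha=v_{\alpha+\beta},\qquad v_\alpha v_\beta=0 .
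$$

Let $E=\mathbb K$ if $m=1$, and $E=\mathbb K[\zeta]/(\zeta^2)$ if $m=2$. Put $\mathcal O=\mathbb K[\Gamma]\otimes E$; this is a truncated polynomial algebra as in 1.2. Embed $U$ in $\mathcal O$ by sending $u_\alpha$ to the group element $\alpha$, and $v_\alpha$ to $u_\alpha\zeta$. Then every $M_f$ becomes multiplication by $f$.

The torus $\mathfrak t$ acts on $\mathcal O$ by the $E$-linear derivations $u_\alpha\mapsto\alpha(t)u_\alpha$. We extend characters $E$-linearly to $E\otimes\mathfrak t$.

**4.3.2. Proposition.** *Each $y\in\mathfrak g_\delta$ acts on $U$ as the restriction of a derivation*
$$
u_\delta(a+c\,\partial_\zeta),\qquad a\in E\otimes\mathfrak t,\quad c\in E, \tag{11}
$$
*where the second term is absent if $m=1$. This defines an embedding $\overline{\mathfrak g}\subset\mathfrak{der}\,\mathcal O$, under which the element $fz$ is the product of the function $f$ and the derivation $z$.*

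*Proof.* By Lemma 4.3.1(1), we have $y(fg)=y(f)g+fy(g)$ whenever $f\in U_\alpha$, $g\in U_\gamma$ and $\gamma\notin\langle\alpha,\delta\rangle$.

Write $y(u_\alpha)=u_{\alpha+\delta}\,a(\alpha)$ with $a(\alpha)\in E$. Then $a(\alpha+\gamma)=a(\alpha)+a(\gamma)$ for $\gamma\notin\langle\alpha,\delta\rangle$. For arbitrary $\alpha,\beta$, choose $\gamma\notin\langle\alpha,\beta,\delta\rangle$ and expand $a(\alpha+\beta+\gamma)$ in two ways. This shows that $a$ is additive, so it is given by an element of $E\otimes\mathfrak t$.

If $m=2$, write $y(v_\alpha)=u_{\alpha+\delta}\big(a(\alpha)\zeta+c(\alpha)\big)$. Apply $y$ to $u_\alpha v_\gamma=v_\alpha u_\gamma$, where $\gamma\notin\langle\alpha,\delta\rangle$. We get $c(\gamma)=c(\alpha)$, so $c$ is constant. This proves (11).

Since $U$ generates $\mathcal O$, we obtain a homomorphism of Lie algebras. It preserves weights and is injective on $\mathfrak t$. It is injective on $\mathfrak g$ by simplicity. The last assertion follows from (10), because the spaces $U_\gamma$ with $\gamma\notin\langle\alpha\rangle$ generate $\mathcal O$. ∎

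### 4.4. Identification

**4.4.1. Theorem.** *In case (III), for $\ell$ sufficiently large, $\mathfrak g$ is $\mathfrak{vect}(\partial)$ with $\ell$ derivations, or $\mathfrak{svect}^{(1)}(\partial,\theta)$ with $\ell+1$ derivations. If $\mathfrak g$ is restricted, it is $\mathfrak{vect}(r;\underline1)$ or $\mathfrak{svect}^{(1)}(r+1;\underline1)$.*

*Proof.* Let $\alpha,\delta$ be independent. Choose $z\in D$ with $\alpha(z)=0$ and $\delta(z)=1$. For $y\in\mathfrak g_\delta$ and $f\in U_\alpha$, the bracket of vector fields gives
$$
y(f)z+fy=[y,fz]\in\mathfrak g_{\alpha+\delta}. \tag{12}
$$

**The case $m=1$.** Here $\mathfrak g_\delta=u_\delta(D_\delta\oplus\mathbb Ka_\delta)$, where $a_\delta\in\mathfrak t$ and $\delta(a_\delta)=1$. Also $P_\delta=D_\delta$, so $\mathfrak g\cap\mathfrak t=D$.

By (12), the space $\mathfrak g_{\alpha+\delta}$ contains $u_{\alpha+\delta}\big(\alpha(a_\delta)z+a_\delta\big)$. The character $\alpha+\delta$ takes the value $1$ on $\alpha(a_\delta)z+a_\delta$. So the class of $a_\delta$ modulo $D$ does not depend on $\delta$.

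If this class is zero, then $\mathfrak g=\mathcal OD=\mathfrak{vect}(\partial)$, where $\partial$ is a basis of $D$.

Otherwise, put $D'=D\oplus\mathbb Ka_\delta$. Define $\theta\in(D')^*$ by $\theta(D)=0$ and $\theta(a_\delta)=1$. For every $\delta\in\Gamma$, including $\delta=0$, the weight $\delta$ part of $\mathfrak g$ is
$$
u_\delta\{a\in D'\mid(\delta+\theta)(a)=0\}.
$$
So $\mathfrak g=\mathfrak{svect}(\partial,\theta)$, where $\partial$ is a basis of $D'$. Being simple, this algebra equals its derived algebra.

**The case $m=2$.** For $y$ as in (11), both $y(u_\delta)=\delta(a)$ and $y(v_\delta)=\delta(a)\zeta+c$ lie in $U_0=\mathbb K$. Hence
$$
\delta(a)=\partial_\zeta c, \tag{13}
$$
and $y\mapsto c$ identifies $\mathfrak g_\delta/B_\delta$ with $E$.

Since $B_\delta=u_\delta(E\otimes D_\delta)$, the class of $a$ in $E\otimes(\mathfrak t/D)$ is a $\mathbb K$-linear function $\Theta_\delta(c)$. Formula (12) with $f=u_\alpha e$ gives
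$$
\Theta_{\alpha+\delta}(ec)=e\,\Theta_\delta(c)\qquad(e\in E).
$$
Taking $e=1$ shows that $\Theta_\delta$ does not depend on $\delta$. It is then $E$-linear. So there is $\vartheta\in E\otimes\mathfrak t$ such that $a+c\vartheta\in E\otimes D$ for all root vectors.

Let $\partial$ consist of a basis of $D$ together with $\partial_\zeta+\vartheta$. These derivations commute and are linearly independent over $\mathcal O$. By the choice of $\vartheta$ and by (13), all root spaces lie in $\mathfrak s=\mathfrak{svect}(\partial,0)$. Hence $\mathfrak g\subset\mathfrak s$.

For $\delta\ne0$, both $\mathfrak g_\delta$ and $\mathfrak s_\delta$ have dimension $2\dim D$, so they coincide. The weight zero part of $\mathfrak s$ is $(E\otimes D)\oplus\mathbb K(\partial_\zeta+\vartheta)$. It meets $\mathfrak t$ in $D$, and its derived algebra is $D$. As $D\subset P(\Gamma)$, we get $\mathfrak g\cap\mathfrak t=D$ and $\mathfrak g=\mathfrak s^{(1)}$.

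**Stable ideals.** In all cases, $D$ separates characters. So a $\partial$-stable ideal of $\mathcal O$ is graded, and it is generated by its intersection with $E$. For $m=2$, this intersection is stable under $\partial_\zeta$. Thus the ideal is $0$ or $\mathcal O$, as required in 1.2.

**The restricted case.** If $\mathfrak g$ is restricted, then $D=\mathfrak t$. For $m=1$, we get $\mathfrak g=\mathfrak{der}\,\mathcal O=\mathfrak{vect}(r;\underline1)$.

For $m=2$, we may take $\vartheta=0$. Put $u_i=u_{\gamma_i}$. Then $\mathfrak s$ consists of all derivations preserving the form
$$
\frac{du_1}{u_1}\wedge\dots\wedge\frac{du_r}{u_r}\wedge d\zeta .
$$
In the coordinates $x_i=1+u_i$ and $x_{r+1}=u_1\cdots u_r\zeta$, this is $dx_1\wedge\dots\wedge dx_{r+1}$. So $\mathfrak g=\mathfrak{svect}^{(1)}(r+1;\underline1)$. ∎

## 5. Classification of Lie algebras and superalgebras

### 5.1. Proof of Theorem A

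Apply Proposition 2.4.1. In case (I), use Propositions 3.2.1 and 3.3.2. Case (II) does not occur for large $\ell$, by Proposition 3.4.2. Case (III) is settled by Theorem 4.4.1. ∎

### 5.2. Proof of Theorem B

For a restricted algebra we have $\ell=r$. If $r>\ell_0$, the results just cited give the four series. So it suffices to bound $\dim\mathfrak g$ in terms of $r$. In cases (I) and (II), such a bound follows from (5).

In case (III), every form $\gamma b_\alpha$ has rank at most $8$. So $N_\alpha$ has codimension at most $8r$ in $\mathfrak g_\alpha$. By (2), the space $\mathfrak q=\mathfrak t\oplus\bigoplus N_\alpha$ is a restricted subalgebra. It is proper, and its codimension $c$ is at most $8r2^r$. The restricted $\mathfrak g$-module induced from the trivial $\mathfrak q$-module has dimension $2^c$. It is nontrivial, hence faithful. Thus $\dim\mathfrak g\le4^c$.

Conversely, in the first two series the diagonal matrices give a toral Cartan subalgebra. In $\mathfrak{vect}(r;\underline1)=\mathfrak{der}\,\mathbb K[\Gamma]$, the torus $\mathfrak t$ is one.

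For the last series, use the coordinates of 4.4. A divergence-free field of weight $\delta\ne0$ has the form
$$
u_\delta\big(t+\zeta z+(\delta(t)\zeta+c)\partial_\zeta\big),\qquad t,z\in\mathfrak t,\quad\delta(z)=0,\quad c\in\mathbb K .
$$
Its square is $t^{[2]}+\delta(t)t+cz$, which lies in $\mathfrak t$. The divergence-free fields of weight zero have derived algebra $\mathfrak t$. So the weight zero part of $\mathfrak{svect}^{(1)}(r+1;\underline1)$ is exactly $\mathfrak t$. ∎

### 5.3. Lie superalgebras

Recall from [BLLS] that method 2 starts with a $\mathbb Z/2$-graded simple Lie algebra, adjoins the squares of its elements of degree $1$, and regards the degree as parity.

**5.3.1. Corollary.** *Let $\mathfrak G$ be a restricted simple Lie superalgebra. Suppose that a torus $\mathfrak t\subset\mathfrak G_{\bar0}$ equals its centralizer in $\mathfrak G$.*

1. *If $\dim(\mathfrak t\cap[\mathfrak G_{\bar1},\mathfrak G_{\bar1}])>\ell_0$, then $\mathfrak G$ is obtained by method 2 from an algebra listed in Theorem A.*
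2. *If $\mathfrak G_{\bar0}=[\mathfrak G_{\bar1},\mathfrak G_{\bar1}]$ and $\dim\mathfrak G>n_0$, then $\mathfrak G$ is an algebra listed in Theorem B, with a $\mathbb Z/2$-grading regarded as parity.*

*Proof.* By [BLLS, §4], there are two possibilities. Either $\mathfrak G$ is the generalized queerification of $[\mathfrak G_{\bar1},\mathfrak G_{\bar1}]$, or the Lie algebra $\mathfrak g=[\mathfrak G_{\bar1},\mathfrak G_{\bar1}]\oplus\mathfrak G_{\bar1}$ is simple and $\mathfrak G$ is obtained from it by method 2.

In the first case, $\mathfrak G_{\bar1}\simeq[\mathfrak G_{\bar1},\mathfrak G_{\bar1}]$ as a $\mathfrak t$-module. So $\mathfrak t$ centralizes a nonzero odd element, contrary to the hypothesis.

In the second case, the underlying Lie algebra of $\mathfrak G$ is restricted and lies between $\mathfrak g$ and $\overline{\mathfrak g}$. So it equals $\overline{\mathfrak g}$, and Theorems A and B apply. ∎

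## 6. Related open problems

1. Find the least possible $\ell_0$. Is it $8$? The main loss in our proof comes from the use of Bézout's theorem in Proposition 3.4.2.

2. List the restricted simple Lie algebras with a toral Cartan subalgebra that lie outside the four series of Theorem B. Their dimensions are bounded, and Proposition 2.4.1 applies to all of them.

3. Remove the assumption that the Cartan subalgebra is toral. The restricted Hamiltonian and contact algebras of large rank do not satisfy it, so the list must grow.

4. Prove an analog of Theorem A for $p=3$.
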